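\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\na}{\nabla}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bRm}{\overline{Rm}}
\newcommand{\bRic}{\overline{Ric}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\begin{center}
{\Large\bf SHARP PSEUDO-LOCALITY FOR A COUPLED RICCI FLOW}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $(M^n,g,\phi)$ be a complete solution of the Ricci flow coupled with the heat equation for a scalar field. We show that an isoperimetric deficit $\delta\le c$ and a bound $R-|\na\phi|^2\ge -r_0^{-2}$ on an initial ball of radius $r_0$ imply $|Rm|\le C(\sqrt\delta/t+1/(r_0\sqrt t))$ near its center for $t\le c\,r_0^2/n$. The constants $c,C$ do not depend on the dimension, and no bound is assumed on the curvature or on $\phi$. The estimate and its range are optimal up to these constants. Dimension-free gap theorems for Ricci-flat manifolds and shrinking solitons follow.
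\end{abstract}

\section{Introduction}

When a scalar field is added to Einstein's equation, the Ricci flow is replaced by the system
\begin{equation}\label{flow}
\partial_t g=-2Ric+2\,d\phi\otimes d\phi,\qquad \partial_t\phi=\Delta\phi .
\end{equation}
Its basic theory is due to List \cite{L}, and to M\"uller \cite{M} for maps into a general target. The Ricci and scalar curvatures give way to
\[
Sic=Ric-d\phi\otimes d\phi,\qquad S=R-|\na\phi|^2 .
\]
We call a solution \emph{complete} if it is smooth on $M\times[0,T]$ and every $g(t)$ is complete. Here $M$ is connected, of dimension $n\ge2$.

Perelman's pseudo-locality theorem \cite{P} says that an almost Euclidean ball cannot at once acquire large curvature under the Ricci flow. Guo, Huang and Phong \cite{GHP} extended it to (\ref{flow}). They showed that for each small $\alpha>0$ there are $\delta,\ve>0$, depending on $\alpha$, $n$ and a bound for $|\phi(0)|$, such that conditions (1) and (2) below give $|Rm|\le\alpha t^{-1}+(\ve r_0)^{-2}$ near $p$ for $t\le(\ve r_0)^2$. Di Matteo \cite{D} treated maps into a closed manifold; with a circle as target, this dispenses with the bound on $\phi(0)$.

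For the Ricci flow itself, Chau, Tam and Yu \cite{CTY} covered complete flows of bounded curvature. Wang \cite{W} replaced the hypotheses by a bound on the local entropy, and Hein and Naber \cite{HN} and Bamler \cite{B} proved related $\ve$-regularity theorems. Recently Huang and Peng \cite{HP1,HP2} removed all curvature assumptions from the theorems of Perelman and Wang. In these works the small parameter comes from a compactness argument, and its dependence on $\alpha$ and $n$ is unknown.

Our aim is to find this dependence. An \emph{absolute} constant is one that depends on nothing, not even on $n$. The norm of a tensor is the square root of the sum of the squares of its components in an orthonormal frame.

\begin{theorem}\label{main}
{\rm [Pseudo-locality]} There are absolute constants $c,C>0$ for which the following holds. Let $(M^n,g(t),\phi(t))$, $t\in[0,T]$, be a complete solution of (\ref{flow}). Let $p\in M$, $r_0>0$ and $0\le\delta\le c$, and suppose that at $t=0$

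\smallskip
{\rm (1)} $S\ge-r_0^{-2}$ on $B_{g(0)}(p,r_0)$;

{\rm (2)} $Area(\partial\Omega)^n\ge(1-\delta)c_nVol(\Omega)^{n-1}$ for all smooth $\Omega\Subset B_{g(0)}(p,r_0)$, where $c_n$ is the Euclidean isoperimetric constant.

\smallskip\noindent
Then
\begin{equation}\label{est}
|Rm|+|\na^2\phi|\le C\Big(\frac{\sqrt\delta}{t}+\frac1{r_0\sqrt t}\Big),\qquad
|\na\phi|^2\le C\Big(\frac\delta t+\frac1{r_0^2}\Big)
\end{equation}
at every $(x,t)$ with $0<t\le\min(T,c\,r_0^2/n)$ and $x\in B_{g(0)}(p,r_0/2)\cup B_{g(t)}(p,r_0/2)$.
\end{theorem}

Thus in the theorem of \cite{GHP} one can take $\delta=c'\alpha^2$ and $\ve=c'\min(\alpha,n^{-1/2})$, with $c'$ absolute. Conditions (1) and (2) can also be replaced by an entropy bound (Theorem \ref{entropy}). To our knowledge, both the rate $\sqrt\delta$ and the independence of the dimension are new even for the Ricci flow on closed manifolds. Each term in the curvature bound, the time interval, and the range of $\delta$ are optimal up to an absolute factor:

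\begin{theorem}\label{sharp}
For every $n\ge3$ there are the following complete solutions with $\phi$ constant.

\smallskip
{\rm (a)} For each small $\ve>0$, two flows on $\R^n\times[0,t_1]$ with $|Rm|(p,t_1)\ge c_1\ve$, where $c_1,t_1>0$ are absolute. The first satisfies {\rm (1), (2)} with $\delta=0$ and $r_0=c_1/\ve$. The second satisfies them with $\delta=\ve^2/c_1$ and every $r_0$.

{\rm (b)} A flow on $S^n$ satisfying {\rm (1), (2)} with $\delta=0$ and $r_0=1$, whose curvature at $p$ blows up by time $9/n$.

{\rm (c)} If $n\ge4$, a static non-flat flow satisfying {\rm (1), (2)} with $\delta=1/2$ and every $r_0$.
\end{theorem}

Anderson \cite{A} proved that a Ricci-flat manifold with almost Euclidean volume growth is flat, and Yokota \cite{Y} proved the analogue for shrinking solitons. Their constants depend on $n$. Pseudo-locality shows that they need not.

\begin{theorem}\label{gapthm}
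There is an absolute constant $c>0$ such that, in every dimension, the following manifolds are flat:

\smallskip
{\rm (a)} complete Ricci-flat manifolds with asymptotic volume ratio at least $1-c$;

{\rm (b)} complete shrinking solitons, normalized by $Ric+\na^2f=g/2$ and $R+|\na f|^2=f$, with $(4\pi)^{-n/2}\int e^{-f}dV\ge1-c$.
\end{theorem}

We do not determine the best values of the absolute constants in these theorems.

The proof of Theorem \ref{main} keeps Perelman's outline: a Harnack inequality, a localized entropy, and the selection of a point of large curvature. To obtain the Harnack inequality without curvature bounds, we use the device of Huang and Peng \cite{HP1,HP2} of testing against an evolving vector field. The main new ingredient is Lemma \ref{gap}, which replaces the compactness argument. It bounds the curvature in a weighted $L^2$ norm by the error in the soliton equation, with absolute constants. That the entropy detects $|Rm|^2$ at infinitesimal scales was shown by Cheng \cite{Ch}.

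\section{The evolution equations}

From now on $c,C$ denote absolute constants, and $\Lambda$ denotes constants which may depend on the solution and on other fixed data. We set $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+S$, and we write $R_{ijij}$ for the sectional curvatures.

The symbol $A*B$ stands for a sum of an absolute number of terms with absolute coefficients. Each term is obtained from $A\otimes B$ by permuting indices and contracting indices of $A$ with indices of $B$. \emph{Two indices of the same factor are never contracted.} By the Cauchy--Schwarz inequality, $|A*B|\le C|A||B|$.

\subsection{The coupled flow as a Ricci flow}

We use a standard dimensional reduction (see \cite{Lo}). Put $\psi=\phi/\sqrt2$ and
\[
\bar g=g+e^{2\psi}dy_1^2+e^{-2\psi}dy_2^2\qquad\text{on }\bar M=M\times(\R/\mathbf Z)^2 .
\]
Let $e_\pm$ be the unit vectors along the two circles. Up to symmetries, the non-zero components of the curvature are
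\[
\bar R_{ijkl}=R_{ijkl},\qquad \bar R_{i\pm j\pm}=\mp\na_i\na_j\psi-\na_i\psi\na_j\psi,\qquad \bar R_{+-+-}=|\na\psi|^2 .
\]
Hence $\bRic$ has horizontal part $Sic$, and $\bRic_{\pm\pm}=\mp\Delta\psi$. So $\bar g(t)$ is a complete Ricci flow of dimension $N=n+2$, and
\begin{equation}\label{norm}
\bar R=S,\qquad |\bRm|^2=|Rm|^2+4|\na^2\phi|^2+3|\na\phi|^4,\qquad S\le N|\bRm| .
\end{equation}
The slices $M\times\{y\}$ are totally geodesic, so $|\na^kRm|\le|\bar\na^k\bRm|$. We identify functions on $M$ with torus-invariant functions on $\bar M$. Their Laplacians, gradient norms and integrals are the same on both spaces.

\subsection{Curvature evolution with absolute constants}

Consider any Ricci flow. Let $D_t$ be the time derivative in an evolving orthonormal frame, and let $\mathcal R_{qp}=[\na_q,\na_p]$ act on the indices of a tensor $A$. The variation of the connection and the Bianchi identity give
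\begin{align*}
[D_t,\na_p]A&=R_{pq}\na_qA+(\na_q\mathcal R_{qp})A,\\
[\Delta,\na_p]A&=R_{pq}\na_qA+(\na_q\mathcal R_{qp})A+2\mathcal R_{qp}\na_qA .
\end{align*}
The traced terms cancel in the difference:
\begin{equation}\label{comm}
(D_t-\Delta)\na_pA=\na_p(D_t-\Delta)A-2\mathcal R_{qp}\na_qA .
\end{equation}
Hamilton's equation \cite{H} has the form $(D_t-\Delta)Rm=Rm*Rm$. Therefore, for $k=0,1,2$,
\begin{equation}\label{Rmk}
\Box|\na^kRm|^2\le-2|\na^{k+1}Rm|^2+C\sum_{j=0}^k|\na^jRm|\,|\na^{k-j}Rm|\,|\na^kRm| .
\end{equation}
For a $1$-form $\xi$ and a solution of $\Box h=0$, we also have
\begin{equation}\label{basic}
\begin{gathered}
\Box R=2|Ric|^2,\qquad \Box\dv\xi=\dv(D_t-\Delta)\xi+2\langle Ric,\na\xi\rangle,\\
(D_t-\Delta)\na h=0,\qquad\Box|\na h|^2=-2|\na^2h|^2,\qquad\Box\Delta h=2\langle Ric,\na^2h\rangle .
\end{gathered}
\end{equation}
All of these will be applied on $\bar M$. On $M$ itself, Bochner's formula gives
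\begin{equation}\label{phi}
\Box|\na\phi|^2=-2|\na^2\phi|^2-2|\na\phi|^4 .
\end{equation}

\section{Maximum principles for complete solutions}

\subsection{Cut-off functions}

Call a locally Lipschitz function $\sigma\ge0$ on $M\times[0,T]$ \emph{admissible} if its sublevel sets are compact, $|\na\sigma|\le2$, and $\Box\sigma\ge0$. Differential inequalities involving $\sigma$ are meant in the barrier sense and in the sense of distributions.

Let $d=d_{g(t)}(p,\cdot)$. The sets $\{d\le r\}$ are compact in $M\times[0,T]$. Indeed, for $t$ near $t_0$ the metrics are close on the compact ball $\bar B_{g(t_0)}(p,2r)$, which therefore contains $\bar B_{g(t)}(p,r)$. In particular $Ric\le\Lambda$ on $\{d\le1\}$. By Perelman's distance estimate (\cite[Lemma 8.3]{P}, \cite[Lemma 4]{GHP}), this upper bound implies $\Box d\ge-\Lambda$ on $\{d>1\}$.

Choose a smooth function $\beta$ with $0\le\beta'\le1$, $\beta=0$ on $[0,2]$, and $\beta'=1$ on $[3,\infty)$. For $\Lambda$ large,
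\[
\sigma_0=\beta(d)+\Lambda t
\]
is admissible, and $|\na\sigma_0|\le1$.

Fix a smooth non-increasing function $\varphi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\varphi'^2\le C\varphi$ and $-\varphi''\le C\varphi$. For admissible $\sigma$, the function $\chi=\chi_{a,\ell}=\varphi((\sigma-a)/\ell)$ has compact support, and
\begin{equation}\label{cut}
|\na\chi|^2\le C\ell^{-2}\chi,\qquad\Box\chi\le C\ell^{-2}\chi .
\end{equation}
Suppose that $0\le\zeta\le1$, $|\na\zeta|^2\le L$ and $\Box\zeta\le L$, and that a tensor $A$ satisfies $\Box|A|^2\le-2|\na A|^2+F$. Absorbing the cross term into $\zeta^2|\na A|^2$, we get
\begin{equation}\label{loc}
\Box(\zeta^2|A|^2)\le\zeta^2F+CL|A|^2 .
\end{equation}

The next lemma is Chen's localization argument \cite{C}.

\begin{lemma}\label{chen}
Let $y$ be smooth on $M\times[a,b]$, let $\gamma>0$ and $L\ge0$, and suppose that $\Box y\le-\gamma y^2$ wherever $y>L$. Then $y\le L+1/(\gamma(t-a))$. If $y\le L$ at $t=a$, then $y\le L$ everywhere.
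\end{lemma}

\pf On $\{\sigma_0<r,\ t>a\}$ the function
\[
\Psi=L+\frac1{\gamma(t-a)}+\frac6{\gamma(r-\sigma_0)^2}
\]
satisfies $\Box\Psi\ge-\gamma\Psi^2$ and blows up at the parabolic boundary. At a positive maximum of $y-\Psi$ we would have $0\le\Box(y-\Psi)\le-\gamma(y^2-\Psi^2)<0$. So $y\le\Psi$, and we let $r\to\infty$. For the second statement, omit the middle term of $\Psi$. Q.E.D.

\medskip
By (\ref{basic}) and (\ref{phi}), every complete solution therefore satisfies
\begin{equation}\label{apriori}
S\ge-\frac N{2t},\qquad|\na\phi|^2\le\frac1{2t}.
\end{equation}

We also need Shi's estimates \cite{Sh}, with absolute constants.

\begin{lemma}\label{shi}
Let $\sigma$ be admissible and $\ell^2\le b\le T$. Suppose that $|\bRm|\le K\le4\ell^{-2}$ where $\sigma\le a+\ell/2$ and $b-\ell^2/2\le t\le b$. Then $|\bar\na^k\bRm|\le CK\ell^{-k}$ for $k=1,2$, where $\sigma\le a+\ell/4$ and $b-\ell^2/4\le t\le b$.
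\end{lemma}

\pf Rescale so that $\ell=1$. Suppose that the derivatives of order less than $k$ are bounded by $CK$ on the support of a cut-off $\zeta$, which is the product of a function $\chi_{a',1/8}$ and a function of $t$ vanishing initially. By (\ref{Rmk}) and (\ref{loc}), for a large absolute $C'$,
\[
\Box\big(\zeta^2|\bar\na^k\bRm|^2+C'|\bar\na^{k-1}\bRm|^2\big)\le CK^2
\]
on this support. The maximum principle gives $|\bar\na^k\bRm|\le CK$ where $\zeta=1$. Apply this for $k=1$ and then for $k=2$, with nested cut-offs. Q.E.D.

\subsection{The heat equation}

The minimal heat kernel is the increasing limit of the Dirichlet kernels of an exhaustion of $M$ \cite[Theorem 24.40]{CC}. For $r<t$, let $P_{r,t}$ be the corresponding solution operator of $\Box$, from time $r$ to time $t$. Its adjoint $P^*_{r,t}$ solves $\Box^*u=0$, from time $t$ to time $r$. Comparison on each domain of the exhaustion, together with Fatou's lemma, gives the following.

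\smallskip
(i) If $z\ge0$ and $\Box z\ge0$, then $z(t)\ge P_{r,t}z(r)$.

(ii) Suppose that $z\ge0$, $F\ge0$ and $\Box^*z\ge-F$ on $M\times[t,b)$, and that $\liminf_{r\to b}z(r)\ge z_b$ pointwise, with $z_b\in C_c(M)$. Then $z(t)+\int_t^bP^*_{t,r}F(r)\,dr\ge P^*_{t,b}z_b$.

\smallskip\noindent
Moreover $P_{r,t}1=1$ (cf.\ \cite{KP}). Indeed, $1-P_{r,t}1$ is a bounded solution which vanishes initially, so it is at most $\kappa\sigma_0$ for every $\kappa>0$. Thus $P^*$ preserves integrals.

The second bound below is a version of an estimate of Bamler and Zhang \cite{BZ}.

\begin{lemma}\label{heat}
Let $h=P_{a,t}h_a$, where $h_a$ is smooth and constant outside a compact set, and $|\na h_a|\le L$. Then
\[
|\na h|\le L,\qquad(\partial_th)^2\le4L^2\Big(S+\frac N{t-a}\Big).
\]
\end{lemma}

\pf We may take $L=1$. Let $\chi=\chi_{\ell,\ell}$ be built from $\sigma_0$. By (\ref{basic}) and (\ref{loc}), $\chi^2|\na h|^2+C\ell^{-2}h^2$ is a subsolution of the heat equation. Hence $\chi^2|\na h|^2\le1+C\ell^{-2}\sup h^2$, and we let $\ell\to\infty$.

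For $\lambda\in\R$ put $z=2S+2\lambda\Delta h+2\lambda^2(1-|\na h|^2)$. Then $z\ge2(S+\lambda\Delta h)$, and by (\ref{basic})
\[
\Box z=4|\bRic|^2+4\lambda\langle\bRic,\bar\na^2h\rangle+4\lambda^2|\bar\na^2h|^2\ge3|\bRic+\lambda\bar\na^2h|^2\ge\frac3N(S+\lambda\Delta h)^2 .
\]
So $\Box z\ge3z^2/(4N)$ where $z<0$. Lemma \ref{chen} gives $S+\lambda\Delta h+\lambda^2\ge z/2\ge-N/(t-a)$. At any given point, choose $\lambda=-\Delta h/2$. Q.E.D.

\section{The Harnack inequality for the conjugate heat equation}

Fix $0<b\le T$, $s>0$, and a non-negative $w\in C^\infty_c(M)$ with $\int w^2dV_{g(b)}=1$. Then $u=P^*_{t,b}w^2$ is smooth on $M\times[0,b]$, positive for $t<b$, and has integral $1$. For $t<b$ set $\tau=s+b-t$ and $u=(4\pi\tau)^{-n/2}e^{-f}$, and define
\[
v^0=(2\Delta f-|\na f|^2+S)u=Su-2\Delta u+\frac{|\na u|^2}u,\qquad v=\tau v^0+(f-n)u .
\]
The corresponding expressions at time $b$ are the continuous, compactly supported functions
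\[
v_b^0=Sw^2-4w\Delta w,\qquad v_b=sv_b^0-w^2\log w^2-\Big(n+\frac n2\log4\pi s\Big)w^2 .
\]
Perelman's identity for the coupled flow (\cite{L}, \cite[\S5.2]{GHP}) is
\begin{equation}\label{per}
\Box^*v=-2\tau\cE u,\qquad\cE=|E|^2+(\Delta\phi-\langle\na f,\na\phi\rangle)^2,\qquad E=Sic+\na^2f-\frac g{2\tau}.
\end{equation}

For the Ricci flow, an inequality of the following type was proved in \cite{HP2}, and the quantity $q$ below is the one used there. We add a source term to the equation for the test field, which makes $q$ a pointwise supersolution.

\begin{proposition}\label{harnack}
For every complete solution, $v(t)\le P^*_{t,b}v_b$ for $0\le t<b$.
\end{proposition}

\pf By continuity it suffices to work on $[a,b]$ with $a>0$. There $S\ge-N/2a$ by (\ref{apriori}).

\smallskip
{\it Step 1: $v^0(a)\le P^*_{a,b}v^0_b$.} In this step we compute on $\bar M$ and omit the bars. Take $0\le h_a\in C_c^\infty(M)$ and $\kappa>0$, and let $h=\kappa+P_{a,t}h_a$. Then $\kappa\le h\le\Lambda$, and $|\na h|\le\Lambda$ by Lemma \ref{heat}. We solve
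\[
(D_t-\Delta)\xi=2Ric(\na h),\qquad\xi(a)=h_a\na f(a),
\]
first with zero boundary values on a torus-invariant exhaustion. Since $\Box|\xi|^2\le2|Ric|^2+\Lambda|\xi|^2$, the function $e^{-\Lambda(t-a)}|\xi|^2-R$ is a subsolution. It is bounded above on the parabolic boundary, uniformly in the domain. A subsequence therefore converges to an invariant solution on $\bar M\times[a,b]$ with
\begin{equation}\label{xi}
|\xi|^2\le\Lambda(1+|R|).
\end{equation}

Put $Y=\xi/h$ and $q=Rh+2\dv(\xi-\na h)-|\xi|^2/h$. By (\ref{basic}) and the contracted Bianchi identity,
\begin{align*}
\Box(Rh)&=2h|Ric|^2-2\langle\na R,\na h\rangle,\\
\Box\dv(\xi-\na h)&=\langle\na R,\na h\rangle+2h\langle Ric,\na Y\rangle+2Ric(\na h,Y),\\
\Box(|\xi|^2/h)&=-2h|\na Y|^2+4Ric(\na h,Y).
\end{align*}
Hence $\Box q=2h|Ric+\na Y|^2$. For $\ve>0$ let $q_\ve=q+\ve(R-|\na h|^2)$, and set $X=|Ric|+|\na Y|+|\na^2h|$. Then
\[
\Box q_\ve=2h|Ric+\na Y|^2+2\ve|Ric|^2+2\ve|\na^2h|^2\ge\Lambda^{-1}X^2,
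\]
while $|q_\ve|\le\Lambda(1+X)$ by (\ref{xi}). Also $q_\ve(a)$ is bounded below, because it equals $(\kappa+\ve)R$ outside a compact set. Lemma \ref{chen}, applied to $-q_\ve$, shows that $q_\ve$ is bounded below on $M\times[a,b]$. By (i) and $P1=1$, we get $\int q_\ve u\,dV|_a\le\int q_\ve u\,dV|_b$. Since $q_\ve\ge q-\ve(N/2a+\sup|\na h|^2)$ and $w$ has compact support, letting $\ve\to0$ gives
\begin{equation}\label{qmon}
\int qu\,dV\Big|_a\le\int qu\,dV\Big|_b .
\end{equation}

We now integrate by parts. At time $b$,
\[
\int qw^2=\int h\big(Rw^2-2\Delta w^2-4w\langle Y,\na w\rangle-|Y|^2w^2\big)\le\int hv_b^0=\kappa\int v_b^0+\int h_aP^*_{a,b}v_b^0 .
\]
At time $a$ we have $|\xi|^2/h\le h_a|\na f|^2$, so
\[
\int qu\ge-\frac{\kappa N}{2a}+\int h_a\big(Ru-2\Delta u+|\na f|^2u\big)=-\frac{\kappa N}{2a}+\int h_av^0 .
\]
Insert these in (\ref{qmon}) and let $\kappa\to0$. Step 1 follows because $h_a$ is arbitrary. It holds for every $a\in(0,b)$, so in particular $\limsup_{t\to b}v\le v_b$ pointwise.

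\smallskip
{\it Step 2.} The function $\gamma(u)=u\log(1+\ve/u)$ is non-negative and concave, and $\gamma-u\gamma'=\ve u/(u+\ve)$. So on $[a,b)$
\[
\Box^*\gamma(u)=-\gamma''|\na u|^2+S(\gamma-u\gamma')\ge-F_\ve,\qquad F_\ve=\frac N{2a}\min(u,\ve).
\]
By (\ref{per}), $v_\ve=v-\gamma(u)$ satisfies $\Box^*v_\ve\le F_\ve$. By Step 1,
\[
v_\ve=\tau v^0-u\log(u+\ve)-\Big(n+\frac n2\log4\pi\tau\Big)u\le P^*_{t,b}U,\qquad U=\Lambda(|v_b^0|+w^2),
\]
where $\Lambda$ depends on $\ve$. Apply (ii) to $z=P^*_{t,b}U-v_\ve$, with $z_b=U-v_b$. This gives
\[
v_\ve(t)\le P^*_{t,b}v_b+\int_t^bP^*_{t,r}F_\ve(r)\,dr .
\]
As $\ve\to0$, the last term tends to zero by dominated convergence, since $P^*_{t,r}u(r)=u(t)$. Q.E.D.

\section{Proof of the Pseudo-Locality Theorem}

\subsection{Logarithmic Sobolev inequalities}

At time $0$, let $\mu(\Omega,\tau)$ be the infimum of
\[
\cW(w,\tau)=\int\big(4\tau|\na w|^2+\tau Sw^2-w^2\log w^2\big)dV-n-\frac n2\log4\pi\tau
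\]
over Lipschitz functions $w\ge0$ with compact support in $\Omega$ and $\int w^2=1$. We shall prove the following statement.

\begin{theorem}\label{entropy}
Theorem \ref{main} remains true if {\rm (1)} and {\rm (2)} are replaced by
\begin{equation}\label{H}
\mu(B_{g(0)}(p,r_0),\tau)\ge-\delta-\tau r_0^{-2}\qquad\text{for }0<\tau\le r_0^2 .
\end{equation}
\end{theorem}

This implies Theorem \ref{main}. Under (2), the Euclidean symmetrization $w^*$ of $w$ satisfies $\int|\na w|^2\ge(1-\delta)^{2/n}\int|\na w^*|^2$ (see \cite[\S5.5]{GHP}), and $w^*$ has the same distribution as $w$. The Euclidean logarithmic Sobolev inequality at scale $(1-\delta)^{2/n}\tau$, together with (1), then gives $\cW(w,\tau)\ge\log(1-\delta)-\tau r_0^{-2}$. For $\delta\le1/2$, this yields (\ref{H}) with $2\delta$ in place of $\delta$.

From now on we assume (\ref{H}), rescale so that $r_0=1$, and write $\omega(t)=\delta+t$. We may assume $T\le c$, so that $\omega\le2c\le1/2$.

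Choose a smooth $h_0:M\to[0,1]$ with $h_0(p)=0$ and $|\na h_0|\le1.1$, equal to $1$ outside a compact subset of $B_{g(0)}(p,1)$. Set
\[
h=P_{0,t}h_0,\qquad\sigma=h+\kappa\sigma_0,\qquad0<\kappa\le1/2 .
\]
By Lemma \ref{heat}, $\sigma$ is admissible. All cut-offs below are built from $\sigma$, and no estimate will depend on $\kappa$.

\subsection{The localized $\cW$-functional}

Let $(\bar x,b)$ be a point with $b>0$ and $\sigma(\bar x,b)\le0.7$. We apply Section 4 to
\[
w^2=m_s\,\zeta^2\,(4\pi s)^{-n/2}e^{-r^2/4s},\qquad r=d_{g(b)}(\bar x,\cdot).
\]
Here $\zeta$ is a fixed smooth cut-off, equal to $1$ near $\bar x$ and supported in a normal ball on which $\sigma(\cdot,b)\le0.8$. The normalizing factor $m_s$ tends to $1$ as $s\to0$. Near $\bar x$ we have $v_b=(\frac12\Delta r^2-n+sS-\log m_s)w^2$, and elsewhere $v_b$ is exponentially small. Therefore
\[
\|v_b\|_{L^1}\to0,\qquad w^2dV\rightharpoonup\delta_{\bar x}\qquad\text{as }s\to0 .
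\]
Write $d\nu_t=u\,dV_{g(t)}$ for the resulting probability measures.

\begin{lemma}\label{good}
Let $0<\theta\le b/2$. For all small $s$ there is a time $t_s\in[b-\theta,b-\theta/2]$ at which
\[
\int_{\{\sigma\le0.8\}}\cE\,d\nu_{t_s}\le\frac{C\omega(b)}{\theta^2},\qquad\frac1{4\theta}\le\lambda:=\frac1{2\tau}\le\frac1\theta .
\]
\end{lemma}

\pf Let $\eta=\chi_{0.8,\,0.1}$ and $z=P^*_{t,b}v_b-v$. Then $z\ge0$ by Proposition \ref{harnack}, and $\Box\eta\le C\eta$. By (\ref{per}),
\[
\frac d{dt}\int\eta z\,dV\le C\int\eta z\,dV-2\tau\int\eta\,\cE\,d\nu_t .
\]
Integrating in time,
\begin{equation}\label{diss}
\int_0^b\!\tau\!\int\eta\,\cE\,d\nu_t\,dt\le C\Big(\|v_b\|_{L^1}-\int\eta v\,dV\Big|_{t=0}\Big).
\end{equation}
Similarly $\frac d{dt}\int\eta\,d\nu_t\le C\int\eta\,d\nu_t$, and this integral equals $1$ at time $b$. So $m=\int\eta\,d\nu_0$ lies in $[e^{-Cb},1]$.

At time $0$ we have $\tau=b+s$, and $\eta$ has compact support in $B_{g(0)}(p,1)$. An integration by parts gives
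\[
\int\eta v\,dV=m\,\cW\big(\sqrt{\eta u/m},\tau\big)-m\log m-\tau\int\frac{|\na\eta|^2}\eta\,d\nu_0+\int\eta\log\eta\,d\nu_0 .
\]
By (\ref{H}), (\ref{cut}) and the inequality $\eta\log\eta\ge\eta-1$, this is at least $-\delta-C(b+s)$. So for small $s$ the left side of (\ref{diss}) is at most $C\omega(b)$. It remains to average over $[b-\theta,b-\theta/2]$, where $\theta/2\le\tau\le2\theta$. Q.E.D.

\medskip
We shall return from time $t_s$ to the point $(\bar x,b)$ as follows. Suppose that $\chi=\chi_{a,\ell}$ equals $1$ at $(\bar x,b)$, and that $\Box(\chi^2|A|^2)\le F$ on $[b-\theta,b]$ for a constant $F\ge0$. Integrating against $u$ gives
\begin{equation}\label{mean}
|A|^2(\bar x,b)\le\int\chi^2|A|^2d\nu_{t_s}+\theta F+o(1)\qquad\text{as }s\to0 .
\end{equation}

\subsection{A quantitative gap lemma}

This subsection concerns one Riemannian manifold and a probability measure $d\nu$ which is a constant multiple of $e^{-f}dV$. We write $\|\cdot\|$ and $\|\cdot\|_4$ for the norms of $L^2(\nu)$ and $L^4(\nu)$. The function $\chi$ is Lipschitz with compact support, $0\le\chi\le1$, and $\lambda>0$ is a constant.

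Set $Ric_f=Ric+\na^2f$, $f_i=\na_if$, and $(\dv_fA)_I=(\na_i-f_i)A_{iI}$, where $I$ is a multi-index of length at most four. Commuting derivatives,
\begin{equation}\label{commf}
\na_p(\dv_fA)_I=(\na_i-f_i)\na_pA_{iI}-(Ric_f)_{pi}A_{iI}+Rm*A .
\end{equation}
Two integrations by parts then give
\begin{equation}\label{boch}
\|\dv_fA\|^2=\int\big(\na_iA_{pI}\na_pA_{iI}+(Ric_f)_{pi}A_{pI}A_{iI}+\langle Rm*A,A\rangle\big)d\nu
\end{equation}
for compactly supported $A$. By approximation, $A$ need only be Lipschitz. The last term is absent for $1$-forms.

\begin{lemma}\label{gapphi}
Let $\cE$ be as in (\ref{per}), with $1/2\tau=\lambda$. Then
\[
\int\chi^2\big(|\na^2\phi|^2+|\na\phi|^4+2\lambda|\na\phi|^2\big)d\nu\le4\int\chi^2\cE\,d\nu+10\int|\na\chi|^2|\na\phi|^2d\nu .
\]
\end{lemma}

\pf Apply (\ref{boch}) to $A=\chi\,d\phi$. Since $Ric_f=\lambda g+E+d\phi\otimes d\phi$,
\begin{align*}
Ric_f(A,A)&\ge\chi^2\big(\lambda|\na\phi|^2+\tfrac12|\na\phi|^4-\tfrac12|E|^2\big),\\
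\na_iA_p\na_pA_i&\ge\tfrac12\chi^2|\na^2\phi|^2-3|\na\chi|^2|\na\phi|^2,\\
(\dv_fA)^2&\le2\chi^2(\Delta\phi-\langle\na f,\na\phi\rangle)^2+2|\na\chi|^2|\na\phi|^2 .
\end{align*}
Combining these gives the lemma. Q.E.D.

\begin{lemma}\label{gap}
Suppose that $|\na\chi|\le\beta\sqrt\lambda$ with $\beta\le1$, and that $|\na^kRm|\le K\lambda^{k/2}$ on $\supp\chi$ for $k=0,1,2$, with $K\le\lambda$. Let $G=Ric_f-\lambda g$ and $\Gamma^2=\int_{\supp\chi}|G|^2d\nu$. Then
\[
\int\chi^2|Rm|^2d\nu\le CK\Gamma+CK^2\Big(\beta+\frac K\lambda\Big).
\]
\end{lemma}

\pf Rescale the metric, keeping $\nu$, so that $\lambda=1$. The left side is at most $K^2$, so we may assume $\Gamma\le K\le1$. For any $A$ supported in $\supp\chi$, (\ref{boch}) gives
\begin{equation}\label{div}
\|\dv_fA\|^2\le\|\na A\|^2+C\|A\|^2+\|A\|_4^2 .
\end{equation}
In particular
\begin{equation}\label{two}
\|\dv_f(\chi Rm)\|\le CK,\qquad\|\dv_f(\chi^2\na Rm)\|\le CK,
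\end{equation}
whichever index carries the divergence.

Let $D=\dv_fRm$. By (\ref{two}), $\|\chi D\|\le CK$. We have $\na_iR_{ijkl}=\na_kR_{lj}-\na_lR_{kj}$ and $\na_k\na_lf_j-\na_l\na_kf_j=-f_iR_{ijkl}$. Adding these,
\begin{equation}\label{dG}
D_{jkl}=\na_kG_{lj}-\na_lG_{kj}.
\end{equation}

\smallskip
{\it Step 1: $D$ controls $Rm$.} The second Bianchi identity gives $\na_iR_{pjkl}\na_pR_{ijkl}=\frac12|\na Rm|^2$. So $A=\chi Rm$ satisfies $\na_iA_{pI}\na_pA_{iI}\ge-3\beta K^2$. Since $Ric_f=g+G$, (\ref{boch}) yields
\[
\|\chi Rm\|^2\le\|\dv_f(\chi Rm)\|^2+3\beta K^2+K^2\Gamma+CK^3\le2\|\chi D\|^2+CK^2(\beta+K).
\]

\smallskip
{\it Step 2: $G$ controls $D$.} Let $Z=\chi^2D$, so that $\|Z\|\le CK$. By (\ref{commf}),
\[
\chi^2\na_pD_{jkl}=(\na_i-f_i)(\chi^2\na_pR_{ijkl})-\na_i(\chi^2)\na_pR_{ijkl}-\chi^2R_{pjkl}+\chi^2(G*Rm+Rm*Rm).
\]
Each term on the right has $L^2$ norm at most $CK$, the first by (\ref{two}). As $\|\chi D\|\le CK$, it follows that $\|\na Z\|\le CK$. Next,
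\[
\|Z\|_4^4=\int\chi^2|Z|^2\langle Z,\dv_fRm\rangle\,d\nu=-\int\na_i\big(\chi^2|Z|^2Z_{jkl}\big)R_{ijkl}\,d\nu\le K\|Z\|_4^2\big(3\|\na Z\|+2\|Z\|\big),
\]
so $\|Z\|_4^2\le CK^2$. Thus (\ref{div}) applies to $Z'_{kjl}=Z_{jkl}$ and gives $\|\dv_fZ'\|\le CK$. Finally, by (\ref{dG}) and the antisymmetry of $Z$ in $k,l$,
\[
\|\chi D\|^2=2\int\na_kG_{lj}\,Z_{jkl}\,d\nu=-2\int G_{lj}(\dv_fZ')_{jl}\,d\nu\le CK\Gamma .
\]
Together with Step 1, this proves the lemma. Q.E.D.

\subsection{The gradient of the scalar field}

\begin{lemma}\label{grad}
On $\{\sigma\le0.7,\ t>0\}$ we have $|\na\phi|^2\le C\omega(t)/t$.
\end{lemma}

\pf Let $(\bar x,b)$ be such a point, and take $\theta=b/2$ and $\chi=\chi_{0.7,\,0.1}$. On $[b/2,b]$ we have $|\na\phi|^2\le1/b$ by (\ref{apriori}). Hence $\Box(\chi^2|\na\phi|^2)\le C/b$, by (\ref{phi}) and (\ref{loc}). Lemmas \ref{good} and \ref{gapphi} give
\[
\frac1b\int\chi^2|\na\phi|^2d\nu_{t_s}\le\frac{C\omega(b)}{b^2}+\frac Cb .
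\]
By (\ref{mean}), $|\na\phi|^2(\bar x,b)\le C\omega(b)/b+C$. This suffices, since $\omega(b)\ge b$. Q.E.D.

\subsection{Point selection}

\begin{lemma}\label{curv}
If $c$ is small enough, then $|\bRm|\le C\sqrt{\omega(t)}/t$ on $\{\sigma\le0.6,\ t>0\}$.
\end{lemma}

\pf On the precompact set $\{\sigma<0.7,\ t>0\}$, which we may assume non-empty, put
\[
\rho=0.7-\sigma,\qquad\Phi=\frac{\sqrt{\omega(t)}}t+\frac1{\rho^2}.
\]
The ratio $|\bRm|/\Phi$ tends to zero as $t\to0$ or $\rho\to0$. So it attains its maximum $\Theta$ at some point $(\bar x,b)$. Since $\sqrt{\omega(t)}/t\ge1$, it suffices to show that $\Theta\le C$. We may assume $\Theta\ge1$. Set
\[
Q=|\bRm|(\bar x,b),\qquad a=\sigma(\bar x,b),\qquad\ell^2=\min(b,Q^{-1}),\qquad\omega=\omega(b).
\]
Then $\ell\le\rho(\bar x,b)$. Where $\sigma\le a+\ell/2$ and $b/2\le t\le b$, we therefore have $\Phi\le4\Phi(\bar x,b)$, and so $|\bRm|\le4Q$.

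Let $\chi=\chi_{a,\ell/4}$ and $\theta=\ve\ell^2$, where $\ve\le1/4$ is an absolute constant to be chosen. The constants $C$ below do not depend on $\ve$. By Lemmas \ref{shi} and \ref{grad}, on $\supp\chi$ and for $b-\theta\le t\le b$,
\begin{equation}\label{bounds}
|\na^kRm|\le CQ\ell^{-k}\quad(k=0,1,2),\qquad|\na\phi|^2\le C\omega/b .
\end{equation}
By (\ref{Rmk}) and (\ref{loc}), we also have $\Box(\chi^2|\bRm|^2)\le CQ^2\ell^{-2}$ at these times. So (\ref{mean}) gives
\begin{equation}\label{e1}
Q^2\le\int\chi^2|\bRm|^2d\nu_{t_s}+C\ve Q^2+o(1).
\end{equation}

We estimate the integral using (\ref{norm}). By Lemmas \ref{good} and \ref{gapphi} and by (\ref{bounds}),
\begin{equation}\label{e2}
\int\chi^2\big(|\na^2\phi|^2+|\na\phi|^4\big)d\nu_{t_s}\le\frac{C\omega}{\theta^2}+\frac{C\omega}{\ell^2b}\le\frac{C\omega}{\theta^2}.
\end{equation}
At time $t_s$ we have $\lambda\ge1/(4\ve\ell^2)$. For small $\ve$, Lemma \ref{gap} thus applies with $K=CQ$ and $\beta=C\sqrt\ve$, and $K/\lambda\le C\ve$. Since $G=E+d\phi\otimes d\phi$, Lemma \ref{good} and (\ref{bounds}) give
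\[
\Gamma\le\frac{C\sqrt\omega}\theta+\frac{C\omega}b\le\frac{C\sqrt\omega}\theta .
\]
Hence
\begin{equation}\label{e3}
\int\chi^2|Rm|^2d\nu_{t_s}\le\frac{CQ\sqrt\omega}\theta+C\sqrt\ve\,Q^2 .
\end{equation}
Combine (\ref{e1}), (\ref{e2}) and (\ref{e3}), and let $s\to0$:
\[
Q^2\le C\sqrt\ve\,Q^2+\frac{CQ\sqrt\omega}\theta+\frac{C\omega}{\theta^2}.
\]
Fix $\ve$ so that $C\sqrt\ve\le1/2$. Then $Q\ell^2\le C_1\sqrt\omega$, with $C_1$ absolute.

Now choose $c$ so that $C_1\sqrt{2c}<1$. Then $Q\ell^2<1$, which forces $\ell^2=b$. Thus $Q\le C_1\sqrt\omega/b$, and $\Theta\le C_1$. Q.E.D.

\subsection{Completion of the proof}

Let $\kappa\to0$ in Lemmas \ref{grad} and \ref{curv}. By (\ref{norm}), the estimates (\ref{est}) hold wherever $h<0.6$ and $0<t\le c$. It remains to locate this set.

After decreasing $c$, we have $S\le N|\bRm|\le N/t$ on it. Lemma \ref{heat} then gives $|\partial_th|\le2.2\sqrt{2N/t}$ there. If $x\in B_{g(0)}(p,1/2)$, then $h(x,0)\le0.55$, and as long as $h(x,\cdot)$ stays below $0.6$,
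\[
h(x,t)\le h(x,0)+7\sqrt{Nt}.
\]
Decrease $c$ again, so that $7\sqrt{Nt}<0.05$ for $t\le c/n$. By continuity, $h(x,t)<0.6$ for all such $t$. In particular $h(p,t)<0.05$. Since $|\na h|\le1.1$, we also get $h<0.6$ on $B_{g(t)}(p,1/2)$. This proves Theorems \ref{entropy} and \ref{main}.

\section{Gap theorems in all dimensions}

We now deduce Theorem \ref{gapthm}, taking $\phi$ constant.

For (a), we use Brendle's isoperimetric inequality \cite{Br}. It states that a complete non-compact manifold with $Ric\ge0$ and asymptotic volume ratio $1-\delta$ satisfies (2) for all domains. Apply Theorem \ref{main} to the static flow and let $r_0\to\infty$. This gives $|Rm|\le C/t$ for every $t>0$, so the metric is flat.

For (b), Li and Wang \cite{LW} proved that every complete shrinking soliton, normalized as in the theorem, satisfies
\[
\mu(M,\tau)\ge\log\Big((4\pi)^{-n/2}\int e^{-f}dV\Big)\qquad\text{for all }\tau>0 .
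\]
By \cite{Z}, the soliton generates a complete Ricci flow on $[0,1)$, with $g(t)$ isometric to $(1-t)g$. Theorem \ref{entropy} with $r_0\to\infty$ gives $\sup|Rm_g|\le C(1-t)/t$. Letting $t\to1$ completes the proof.

\appendix
\section{Appendix: proof of Theorem \ref{sharp}}

\noindent{\bf Part (a).} Let $k\neq0$ be a symmetric, trace-free, divergence-free Schwartz tensor on $\R^3$. To obtain one, choose its Fourier transform smooth, real, even, compactly supported away from the origin, trace-free, and annihilating the frequency vector. Put
\[
A=I+\ve k,\qquad g_\ve=(\det A)A^{-2},\qquad U=(1+|x|^2)^{-1/2},\qquad\gamma=1+L\ve^2U,
\]
where $L\ge0$ is a constant. We use the metrics $\gamma^4g_\ve$ and their products with $\R^{n-3}$.

Since $g_\ve=I-2\ve k+O(\ve^2)$, its Ricci tensor is $\ve\Delta k+O(\ve^2)$. Its scalar curvature vanishes to first order, so $|R|\le C\ve^2U^5$. For $L=0$, condition (1) therefore holds with $r_0=c_1/\ve$. The scalar curvature of $\gamma^4g_\ve$ is $\gamma^{-5}(R\gamma-8\Delta_{g_\ve}\gamma)$, and $\Delta_{g_\ve}U\le-2U^5$ for small $\ve$. So it is non-negative for a large fixed $L$, and then (1) holds for every $r_0$.

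To check (2) we use Serre's argument for divergence-free tensors \cite{Se}. The product metric has volume form $\varrho\,dx$, where $\varrho=\gamma^6(\det A)^{1/2}$. On a hypersurface with Euclidean unit normal $\mathbf n$, its area density is
\[
|(\gamma^4A\oplus\varrho I_{n-3})\mathbf n|\ge|\tilde A\mathbf n|,\qquad\tilde A=A\oplus\varrho I_{n-3}.
\]
The tensor $\tilde A$ is positive and divergence-free. Moreover $\det\tilde A\ge(1-\delta)\varrho^{n-1}$, with $1-\delta=(1+L\ve^2)^{-12}$.

Given $\Omega$, let $\na\psi$ be the Brenier map from $\varrho\,dx|_\Omega$ to Lebesgue measure on the centered ball $B_r$ of the same mass. Thus $\psi$ is convex, $|\na\psi|\le r$, and $\det\na^2\psi=\varrho$ almost everywhere in $\Omega$. By the arithmetic-geometric mean inequality,
\[
n(1-\delta)^{1/n}\varrho\le\operatorname{tr}(\tilde A\na^2\psi)\le\dv(\tilde A\na\psi)
\]
as measures on $\Omega$. Integration gives $n(1-\delta)^{1/n}Vol(\Omega)\le r\,Area(\partial\Omega)$, which is (2). Here $\delta=0$ if $L=0$, and $\delta\le C\ve^2$ for the other choice of $L$.

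Choose $p$ with $\Delta k(p)\neq0$, so that $|Rm|(p)\ge c\ve$ for both metrics. Their curvature and each of its derivatives are $O(\ve)$. By (\ref{Rmk}) and the maximum principle, Shi's solutions \cite{Sh} on $\R^3$ exist up to time $1$, with $|Rm|+|\na^2Rm|\le C\ve$. Hence $|D_tRm|\le C\ve$, and $|Rm|(p,t_1)\ge c_1\ve$ for a small fixed $t_1$. Taking the product with $\R^{n-3}$ changes none of these constants.

\medskip
\noindent{\bf Part (b).} Let $g=dr^2+\psi(r)^2g_{S^{n-1}}$, $0\le r\le4$. We take $\psi$ smooth, concave and symmetric about $r=2$, with $\psi=r$ on $[0,1]$ and $\psi''(2)<0$. The unit ball about the pole $p$ is Euclidean, so (1) and (2) hold. For $f=n\psi^2/16$,
\[
R+2\Delta f-|\na f|^2=(n-1)(n-2)\frac{1-\psi'^2}{\psi^2}+n^2\psi'^2\Big(\frac14-\frac{\psi^2}{64}\Big)-\psi''\Big(\frac{2(n-1)}\psi-\frac{n\psi}4\Big).
\]
Since $\psi\le2$, $|\psi'|\le1$ and $n\ge3$, this is at least $n^2/18$. For every $w$,
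\[
\int(4|\na w|^2+Rw^2)\ge\int(R+2\Delta f-|\na f|^2)w^2 .
\]
So the lowest eigenvalue $\lambda_1$ of $-4\Delta+R$ is at least $n^2/18$. Perelman's inequality $\lambda_1'\ge2\lambda_1^2/n$ \cite{P} shows that the flow becomes singular by time $9/n$.

The curvature operator of $g$ is non-negative, and positive at $r=2$. It is therefore positive for $t>0$ \cite{H}, and the flow shrinks to a round point \cite{BW}. In particular the curvature blows up at $p$.

\medskip
\noindent{\bf Part (c).} The product of the Eguchi--Hanson metric with $\R^{n-4}$ is Ricci-flat and non-flat, with asymptotic volume ratio $1/2$. By \cite{Br}, it satisfies (2) with $\delta=1/2$. Q.E.D.

\end{document}
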